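\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}

\title{Virtual fibering of products via $L^2$ homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed smooth aspherical manifold whose fundamental group virtually embeds in a right-angled Artin group. We prove that $M\times M$ has a finite cover fibering smoothly over the circle if and only if the $L^2$-Betti numbers of $M$ vanish in every characteristic. Using the recently announced $\F_p$-Singer theorem for hyperbolic manifolds, we also show that the product of any two closed odd-dimensional arithmetic hyperbolic manifolds of simplest type virtually fibers. The virtual fibering conjecture for a single hyperbolic manifold is not settled here.
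\end{abstract}
\maketitle

\section{Introduction}

All manifolds are smooth, connected and of positive dimension. A closed manifold \emph{virtually fibers} if one of its finite covers is a smooth fiber bundle over the circle. Agol proved that closed hyperbolic $3$-manifolds virtually fiber \cite{A2}, and the same is conjectured for finite volume hyperbolic manifolds of every odd dimension \cite[Conjecture 4.8]{K2}. We study the question for products. Recall that an arithmetic hyperbolic manifold is \emph{of simplest type} if it is defined by a quadratic form over a totally real field. Closed ones exist in every dimension at least $2$.

\begin{theo}\label{thm:hyp}
Let $M_1$ and $M_2$ be closed arithmetic hyperbolic manifolds of simplest type, of odd dimensions at least $3$. Then $M_1\times M_2$ virtually fibers.
\end{theo}

\begin{rema}
If one factor has dimension $3$, this follows from Agol's theorem. Otherwise neither factor is known to fiber virtually. To our knowledge, the theorem gives the first closed locally symmetric manifolds that fiber over the circle and whose universal cover has no Euclidean factor and no factor $\mathbb H^3$. A product of even-dimensional closed hyperbolic manifolds never virtually fibers, since its Euler characteristic is non-zero.
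\end{rema}

Theorem \ref{thm:hyp} follows from a criterion for aspherical manifolds. Let $G$ be a RFRS (residually finite rationally solvable) group \cite{A1} and let $\F$ be a field. By \cite{J}, the algebra $\F G$ embeds in a canonical division ring $\D_{\F G}$, its Hughes-free division ring. Put
\[
b_i^{(2)}(G;\F)=\dim_{\D_{\F G}}H_i(G;\D_{\F G}).
\]
These numbers are multiplied by the index on passing to a finite index subgroup, and for $\F=\Q$ they are the usual $L^2$-Betti numbers (see \cite{Fi}). A virtually RFRS group is \emph{$L^2$-acyclic over $\F$} if they all vanish for a finite index RFRS subgroup. We use the same term for an aspherical manifold with this fundamental group. Subgroups of right-angled Artin groups are virtually RFRS \cite{A1}. Our main result is the following.

\begin{theo}\label{thm:main}
Let $M_1$ and $M_2$ be closed aspherical manifolds whose fundamental groups virtually embed in right-angled Artin groups, with $\dim M_1+\dim M_2\geq 6$. Suppose that $M_1$ is $L^2$-acyclic over $\Q$ and that $M_2$ is $L^2$-acyclic over $\F_p$ for every prime $p$. Then $M_1\times M_2$ virtually fibers.
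\end{theo}

For squares the condition is also necessary.

\begin{coro}\label{cor:square}
Let $M$ be a closed aspherical manifold whose fundamental group virtually embeds in a right-angled Artin group. Then $M\times M$ virtually fibers if and only if $M$ is $L^2$-acyclic over $\Q$ and over every $\F_p$.
\end{coro}

Each further factor gives one further circle.

\begin{theo}\label{thm:tori}
Let $r\geq1$. Let $M_0,\dots,M_r$ be closed aspherical manifolds of dimension at least $3$ whose fundamental groups virtually embed in right-angled Artin groups. Suppose that they are $L^2$-acyclic over $\Q$ and over every $\F_p$. Then there are a finite cover $F_0$ of $M_0\times\dots\times M_r$, a surjection $(\Phi_1,\dots,\Phi_r):\pi_1F_0\to\Z^r$, and smooth bundles of closed aspherical manifolds
\[
F_a\longrightarrow F_{a-1}\longrightarrow S^1\qquad(1\leq a\leq r)
\]
such that the $a$-th projection induces the restriction of $\Phi_a$. In particular the kernel of $\pi_1F_0\to\Z^r$ is the fundamental group of a closed aspherical manifold.
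\end{theo}

To apply these results to hyperbolic manifolds we use the following case of the $\F_p$-Singer conjecture.

\begin{theo}[\cite{S}]\label{thm:singer}
A closed odd-dimensional arithmetic hyperbolic manifold of simplest type is $L^2$-acyclic over $\F_p$ for every prime $p$.
\end{theo}

\begin{rema}
The paper \cite{S} is a recent preprint, and we have not checked its proof. Among our results only Theorem \ref{thm:hyp} depends on it. The dependence cannot be avoided: by Corollary \ref{cor:square}, Theorem \ref{thm:hyp} implies Theorem \ref{thm:singer}.
\end{rema}

In dimension greater than $3$, fibered hyperbolic manifolds were constructed by Italiano, Martelli and Migliorini in dimension $5$ \cite{IMM} and by Guo in dimension $7$ \cite{Gu}. These examples have finite volume, and we know of no closed one. On the algebraic side, Kielak \cite{K1} and Fisher \cite{Fi} showed that for RFRS groups the vanishing of $L^2$-Betti numbers over a field yields a virtual map onto $\Z$ whose kernel has finiteness properties over that field. Fisher, Italiano and Kielak \cite{FIK} treated all fields at once for Poincar\'e duality groups. Avramidi, Okun and Schreve \cite{AOS} showed that positive characteristic gives real obstructions to virtual fibering. To obtain a fibration from Farrell's theorem, however, the kernel must be of type $FP$ over $\Z$, and information over fields does not provide this. Our contribution is the passage from fields to $\Z$ for a product.

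Here is the idea. Consider the complex
\begin{equation}\label{eq:example}
\Z[t^{\pm1}]\xrightarrow{\ 2-3t+2t^2\ }\Z[t^{\pm1}].
\end{equation}
It becomes acyclic over $\F((t))$ for every field $\F$, but not over $\Z((t))$. On its homology over $\Z((t))$, multiplication by $2$ raises the order in $t$, and it has an inverse that lowers the order by a bounded amount. Now take the tensor product of two such complexes and give the first variable a much larger weight than the second. Divide by $2$ in the second factor and multiply by $2$ in the first. The result is the identity, yet it raises the total order, so the homology vanishes. Proposition \ref{prop:tensor} carries this out for chain complexes over non-commutative group rings.

Sch\"utz \cite{Sc} already used torsion to show that a product of two groups can have vanishing integral Novikov homology in a range where the product formula predicts otherwise. Over a field the product formula holds \cite{BG}. In our situation the same primes may occur in both factors, and the vanishing comes from the choice of weights.

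Section \ref{sec:alg} contains the algebra, and the theorems are proved in Section \ref{sec:geo}. The argument needs two commuting factors. For a single hyperbolic manifold one would have to exclude non-invertible leading coefficients as in \eqref{eq:example}, and we do not know how to do so.

\section{Algebra}\label{sec:alg}

\subsection{Novikov homology}

In this section all groups are of type $F$, that is, they have a finite classifying space. For such a group $G$, let $C(G)$ be the cellular chain complex of the universal cover of a finite classifying space. It is a bounded complex of finitely generated free $\Z G$-modules, and we fix a basis of it. For a product we take $C(G\times G')=C(G)\otimes_\Z C(G')$ with the product basis.

Let $R$ be a non-zero commutative ring and let $\varphi\in H^1(G;\R)=\operatorname{Hom}(G,\R)$ be a character. The Novikov ring $\widehat{RG}^{\varphi}$ consists of the formal sums $\sum a_gg$, with $a_g\in R$, such that for each $c\in\R$ only finitely many $g$ satisfy $a_g\neq0$ and $\varphi(g)\leq c$.

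\begin{defi}
We write $\A(G;R)$ for the set of characters $\varphi$ such that both complexes $\widehat{RG}^{\pm\varphi}\otimes_{\Z G}C(G)$ are acyclic.
\end{defi}

This set does not depend on the classifying space. It does not contain $0$, because $H_0(G;RG)=R$.

For an $RG$-linear endomorphism $T$ of the graded module $R\otimes C(G)$, let $v_\varphi(T)$ be the minimum of $\varphi$ on the finitely many group elements that occur in the matrix of $T$. We set $v_\varphi(0)=+\infty$. If $T$ is homogeneous of degree $|T|$, we put
\[
[\partial,T]=\partial T-(-1)^{|T|}T\partial .
\]
With the sign rule $(A\otimes B)(x\otimes y)=(-1)^{|B||x|}Ax\otimes By$, we have
\begin{equation}\label{eq:leibniz}
[\partial,A\otimes B]=[\partial,A]\otimes B+(-1)^{|A|}A\otimes[\partial,B].
\end{equation}

The next two lemmas are standard; compare \cite{BR}.

\begin{lemm}\label{lem:crit}
The complex $\widehat{RG}^{\varphi}\otimes_{\Z G}C(G)$ is acyclic if and only if $R\otimes C(G)$ has an $RG$-linear endomorphism $h$ of degree $1$ with
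\[
v_\varphi(1-[\partial,h])>0.
\]
\end{lemm}

\begin{proof}
A bounded acyclic complex of free modules has a contraction $\hat h$. Choose $c$ with $c+v_\varphi(\partial)>0$. Let $h$ be obtained from the matrix of $\hat h$ by deleting the terms $a_gg$ with $\varphi(g)>c$. Then $h$ has entries in $RG$, and $1-[\partial,h]=[\partial,\hat h-h]$ involves only elements $g$ with $\varphi(g)>0$.

Conversely, put $T=1-[\partial,h]$ and suppose $v_\varphi(T)>0$. The series $\sum_{n\geq0}T^n$ converges over the Novikov ring. So $[\partial,h]$ is a null-homotopic automorphism of the Novikov complex, which is therefore acyclic.
\end{proof}

\begin{lemm}\label{lem:basic}
The sets $\A(G;R)$ have the following properties.
\begin{enumerate}
\item $\A(G;R)$ is open in $H^1(G;\R)$ and stable under multiplication by non-zero real numbers.
\item If $H$ has finite index in $G$, then $\varphi\in\A(G;R)$ if and only if $\varphi|_H\in\A(H;R)$.
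\item $\A(G;\Q)$ is the union of the sets $\A(G;\Z[1/N])$, and these increase when $N$ is replaced by a multiple.
\item If $m\geq2$ and $\varphi\in\A(G;\F_p)$ for every prime $p\mid m$, then $\varphi\in\A(G;\Z/m)$.
\item If $\varphi\in\A(G;R)$ and $\varphi'$ is any character of $G'$, then $(\varphi,\varphi')\in\A(G\times G';R)$.
\end{enumerate}
\end{lemm}

\begin{proof}
For a fixed $h$, the condition of Lemma \ref{lem:crit} says that $\varphi$ is positive on a finite subset of $G$. This gives (1). It also gives (3), since $h$ has finitely many coefficients. Point (2) follows from the identification $\widehat{RG}^{\varphi}=\widehat{RH}^{\varphi}\otimes_{\Z H}\Z G$.

An exact sequence $0\to\Z/a\to\Z/ab\to\Z/b\to0$ induces an exact sequence of Novikov modules, because a series can be lifted without changing its support. Since $C(G)$ is free, (4) follows by induction on the number of prime factors of $m$. For (5), apply Lemma \ref{lem:crit} to $h\otimes1$.
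\end{proof}

\subsection{Some results of Kielak and Fisher}

The following theorem is due to Kielak for $\F=\Q$ \cite[Theorem 5.2]{K1}. It was extended to all fields by Fisher \cite[\S5]{Fi}, using \cite{J}.

\begin{theo}\label{thm:KF}
Let $G$ be a RFRS group of type $F$ which is $L^2$-acyclic over a field $\F$. Then $G$ has a finite index subgroup $H$ such that the closure of $\A(H;\F)$ in $H^1(H;\R)$ contains the restriction of every character of $G$. In particular $\A(H;\F)$ is not empty.
\end{theo}

We will also use the converse \cite{Fi}: if a RFRS group of type $F$ maps onto $\Z$ with kernel of type $F$, then it is $L^2$-acyclic over every field.

The closure statement allows us to treat several coefficient rings at once; compare \cite{FIK}.

\begin{lemm}\label{lem:simul}
Let $N\geq2$. Let $G$ be a RFRS group of type $F$ which is $L^2$-acyclic over $\F_p$ for every prime $p\mid N$. There are a finite index subgroup $H$ and a surjection $\varphi:H\to\Z$ such that $\varphi\in\A(H;\F_p)$ for every $p\mid N$. If $\A(G;\Z[1/N])$ is not empty, we can also require $\varphi\in\A(H;\Z[1/N])$.
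\end{lemm}

\begin{proof}
Let $\mathcal R$ be a finite set of rings. Suppose that $H$ has finite index in $G$ and that a character $\chi$ of $H$ lies in $\A(H;R)$ for all $R\in\mathcal R$. Let $p\mid N$. The group $H$ is RFRS and $L^2$-acyclic over $\F_p$. By Theorem \ref{thm:KF} it has a finite index subgroup $H'$ such that $\chi|_{H'}$ lies in the closure of $\A(H';\F_p)$. By Lemma \ref{lem:basic}(1) and (2), the set $\bigcap_{R\in\mathcal R}\A(H';R)$ is an open neighborhood of $\chi|_{H'}$. It therefore meets $\A(H';\F_p)$, and we may add $\F_p$ to $\mathcal R$.

Start with $\mathcal R=\emptyset$, or with $\mathcal R=\{\Z[1/N]\}$ in the second case, and add the primes dividing $N$ one at a time. The final intersection is open and non-empty, so it contains a rational character. This character is non-zero, and a multiple of it has image $\Z$.
\end{proof}

\subsection{Tensor products}

The following proposition is the main step. The groups need not be RFRS.

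\begin{prop}\label{prop:tensor}
Let $N\geq2$. Suppose that $\varphi_1\in\A(G_1;\Z[1/N])$ and that $\varphi_2\in\A(G_2;\F_p)$ for every prime $p\mid N$. There is a constant $\Lambda>0$ such that
\[
(s\varphi_1,t\varphi_2)\in\A(G_1\times G_2;\Z)
\]
for all real numbers $s,t$ with $t\neq0$ and $|s|>\Lambda|t|$.
\end{prop}

\begin{proof}
Write $C_i=C(G_i)$, $G=G_1\times G_2$ and $\psi=(s\varphi_1,t\varphi_2)$. The hypotheses do not change when $\varphi_1$ or $\varphi_2$ is replaced by its negative. So it suffices to find $\Lambda$ such that
\[
\widehat C=\widehat{\Z G}^{\psi}\otimes_{\Z G}(C_1\otimes C_2)
\]
is acyclic when $t>0$ and $s>\Lambda t$. We can then take the largest of the constants for the four choices of signs.

Apply Lemma \ref{lem:crit} to $\varphi_1$ over $\Z[1/N]$ and clear denominators. We obtain an integer $m=N^e$, with $e\geq1$, and $\Z G_1$-linear endomorphisms $h$ and $U$ of $C_1$, of degrees $1$ and $0$, such that
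\begin{equation}\label{eq:first}
[\partial,h]=m-U,\qquad v_{\varphi_1}(U)>0.
\end{equation}

By Lemma \ref{lem:basic}(4) we have $\varphi_2\in\A(G_2;\Z/m)$. Apply Lemma \ref{lem:crit} over $\Z/m$ and lift the resulting matrix to a $\Z G_2$-linear endomorphism $k$ of $C_2$ of degree $1$. In the matrix of $1-[\partial,k]$, the coefficient of every $g$ with $\varphi_2(g)\leq0$ is divisible by $m$. Separating these terms from the others, we get $\Z G_2$-linear endomorphisms $S$ and $T$ of degree $0$ with
\begin{equation}\label{eq:second}
[\partial,k]=1-T-mS,\qquad v_{\varphi_2}(T)>0.
\end{equation}
Note that $S$ and $T$ need not be chain maps.

Consider the following endomorphism of $C_1\otimes C_2$, of degree $1$:
\[
\Theta=1\otimes k+h\otimes S.
\]
By \eqref{eq:leibniz}, \eqref{eq:first} and \eqref{eq:second},
\begin{align*}
[\partial,\Theta]&=1\otimes(1-T-mS)+(m-U)\otimes S-h\otimes[\partial,S]\\
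&=1-P-Q,
\end{align*}
where
\[
P=1\otimes T+U\otimes S,\qquad Q=h\otimes[\partial,S].
\]

Choose real numbers $\delta,B>0$ with $v_{\varphi_1}(U)\geq\delta$ and $v_{\varphi_2}(S)\geq-B$, and put $\Lambda=B/\delta$. If $t>0$ and $s>\Lambda t$, then
\[
v_\psi(1\otimes T)\geq t\,v_{\varphi_2}(T)>0,\qquad v_\psi(U\otimes S)\geq s\delta-tB>0.
\]
Hence $1-P$ is invertible on $\widehat C$, with inverse $\sum_{n\geq0}P^n$. Both $P$ and this inverse preserve the bigrading of $\widehat C$.

We have no useful bound on $v_\psi(Q)$, but none is needed. The map $Q$ has bidegree $(1,-1)$, and so has $(1-P)^{-1}Q$. Since $C_1$ is bounded, $(1-P)^{-1}Q$ is nilpotent. Therefore
\[
[\partial,\Theta]=(1-P)\bigl(1-(1-P)^{-1}Q\bigr)
\]
is invertible. Thus $\widehat C$ has a null-homotopic automorphism, and it is acyclic.
\end{proof}

\section{Geometry}\label{sec:geo}

\subsection{Farrell's theorem}

We first recall how Novikov homology controls kernels. Let $\Sigma^1(G)\supset\Sigma^2(G)$ be the homotopical Bieri--Neumann--Strebel--Renz invariants, viewed as sets of non-zero characters. We only use the following facts about them.

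\begin{theo}\label{thm:sigma}
Let $G$ and $G'$ be groups of type $F$. Let $\Phi:G\to\Z^r$ be a surjection, and let $V$ be the set of non-zero characters that factor through $\Phi$.
\begin{enumerate}
\item $\A(G;\Q)\subset\Sigma^1(G)$.
\item If $V\subset\A(G;\Z)$, then $\ker\Phi$ is of type $FP_\infty$ over $\Z$.
\item If $V\subset\Sigma^2(G)$, then $\ker\Phi$ is finitely presented.
\item If $\varphi\in\Sigma^1(G)$ and $\varphi'$ is a non-zero character of $G'$, then $(\varphi,\varphi')\in\Sigma^2(G\times G')$.
\end{enumerate}
\end{theo}

Point (1) is Sikorav's criterion; see \cite[\S5]{Fi} for this criterion in all degrees and with arbitrary coefficients. Point (2) combines it with \cite[Theorem B]{BR}. Point (3) is due to Renz \cite{R}. Point (4) is a case of Meinert's inequality \cite{Ge}.

\begin{lemm}\label{lem:dom}
Let $G=G_0\times\dots\times G_n$ be a product of groups of type $F$ and let $\Phi:G\to\Z^r$ be a surjection. Suppose that for each non-zero character $\psi=(\psi_0,\dots,\psi_n)$ factoring through $\Phi$ there are indices $i\neq j$ with
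\[
\psi_i\in\A(G_i;\Q),\qquad\psi_j\neq0,\qquad(\psi_i,\psi_j)\in\A(G_i\times G_j;\Z).
\]
Then $\ker\Phi$ has a finitely dominated classifying space.
\end{lemm}

\begin{proof}
Each such $\psi$ lies in $\A(G;\Z)$ by Lemma \ref{lem:basic}(5). It also lies in $\Sigma^2(G)$, by points (1) and (4) of Theorem \ref{thm:sigma} applied to $G_i$ and the product of the other factors. So $\ker\Phi$ is finitely presented and of type $FP_\infty$. As a subgroup of $G$ it has finite cohomological dimension, so it is of type $FP$. By Wall's theorem \cite{W}, a finitely presented group of type $FP$ has a finitely dominated classifying space.
\end{proof}

\begin{theo}[Farrell \cite{Fa}, Siebenmann \cite{Si}]\label{thm:farrell}
Let $X$ be a closed manifold of dimension at least $6$ with $\operatorname{Wh}(\pi_1X)=0$. Let $\Phi:\pi_1X\to\Z$ be a surjection whose associated infinite cyclic cover is finitely dominated. Then $\Phi$ is induced by a smooth bundle projection $X\to S^1$.
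\end{theo}

\begin{rema}\label{rem:wh}
By Bartels and L\"uck \cite{BL}, the Whitehead group of a torsion-free subgroup of a CAT(0) group vanishes. This applies to every subgroup of a finitely generated right-angled Artin group, and hence to every subgroup of a finite product of such groups.
\end{rema}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:hyp}}

Let $M_1$ and $M_2$ be as in Theorem \ref{thm:main} and put $G_i=\pi_1M_i$. We may replace each $M_i$ by a finite cover as often as needed. So we assume that $G_i$ is RFRS and embeds in a right-angled Artin group, which we may take to be finitely generated.

By Theorem \ref{thm:KF} we may assume that $\A(G_1;\Q)$ is not empty. By Lemma \ref{lem:basic}(1) and (3), there are $N\geq2$ and a surjection $\varphi_1:G_1\to\Z$ with $\varphi_1\in\A(G_1;\Z[1/N])$. With $N$ fixed, we apply Lemma \ref{lem:simul} to $G_2$. After passing to a cover of $M_2$, we get a surjection $\varphi_2:G_2\to\Z$ lying in $\A(G_2;\F_p)$ for all $p\mid N$.

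Let $\Lambda$ be given by Proposition \ref{prop:tensor}, choose an integer $L>\Lambda$, and define
\[
\Phi:G_1\times G_2\to\Z,\qquad\Phi(g_1,g_2)=L\varphi_1(g_1)+\varphi_2(g_2).
\]
This map is onto, and each of its non-zero real multiples satisfies the hypothesis of Lemma \ref{lem:dom}. The associated infinite cyclic cover of $M_1\times M_2$ is a classifying space for $\ker\Phi$, so it is finitely dominated. By Theorem \ref{thm:farrell} and Remark \ref{rem:wh}, $M_1\times M_2$ fibers over the circle. This proves Theorem \ref{thm:main}.

Now let $M_1$ and $M_2$ be as in Theorem \ref{thm:hyp}. Their fundamental groups virtually embed in right-angled Artin groups \cite{BHW}, and their dimensions add up to at least $6$. The manifold $M_1$ is $L^2$-acyclic over $\Q$ by Dodziuk's theorem \cite{D}, and $M_2$ is $L^2$-acyclic over every $\F_p$ by Theorem \ref{thm:singer}. So Theorem \ref{thm:main} applies. \qed

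\subsection{Proof of Corollary \ref{cor:square}}

Suppose that $M$ is $L^2$-acyclic over all prime fields. If $\dim M\geq3$, Theorem \ref{thm:main} applies. If $\dim M\leq2$, then $\chi(M)=0$ shows that $M$ is finitely covered by a circle or a torus, and the conclusion is clear.

Conversely, suppose that $M\times M$ virtually fibers. Let $G$ be a finite index RFRS subgroup of $\pi_1M$ and let $\F$ be a field. A finite cover of a fibered manifold is fibered, and the fibers here are closed and aspherical. So a finite index subgroup of $G\times G$ maps onto $\Z$ with kernel of type $F$. By the converse to Theorem \ref{thm:KF}, $G\times G$ is $L^2$-acyclic over $\F$.

The division closures of $\F[G\times1]$ and $\F[1\times G]$ in $\D_{\F[G\times G]}$ are Hughes-free, so both are isomorphic to $\D_{\F G}$ by uniqueness of Hughes-free division rings (see \cite{J}). They commute with each other, because centralizers in a division ring are division subrings. We thus have a ring homomorphism
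\[
\D_{\F G}\otimes_\F\D_{\F G}\to\D_{\F[G\times G]}.
\]
The complex $\D_{\F G}\otimes_{\Z G}C(G)$ is homotopy equivalent to its homology, which is free. Taking its tensor square over $\F$ and extending scalars gives
\[
b_n^{(2)}(G\times G;\F)=\sum_{i+j=n}b_i^{(2)}(G;\F)\,b_j^{(2)}(G;\F).
\]
The left side vanishes for all $n$ and the terms on the right are non-negative. Hence $b_i^{(2)}(G;\F)=0$ for all $i$. \qed

\subsection{Proof of Theorem \ref{thm:tori}}

Put $G_l=\pi_1M_l$. After passing to finite covers, each $G_l$ is a RFRS subgroup of a right-angled Artin group with $\A(G_l;\Q)\neq\emptyset$. By Lemma \ref{lem:basic}(3), there is one integer $N\geq2$ such that all the sets $\A(G_l;\Z[1/N])$ are non-empty. By Lemma \ref{lem:simul}, after further covers there are surjections
\[
\varphi_l:G_l\to\Z,\qquad\varphi_l\in\A(G_l;\Z[1/N])\cap\bigcap_{p\mid N}\A(G_l;\F_p).
\]
Proposition \ref{prop:tensor} applies to each ordered pair $(\varphi_i,\varphi_j)$ with $i\neq j$. Let $\Lambda$ be the largest of the resulting constants and let $L\geq\Lambda+1$ be an integer. Put $F_0=M_0\times\dots\times M_r$, view the $\varphi_l$ as characters of $\pi_1F_0$, and define
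\[
\Phi_l=\varphi_l-L^l\varphi_0\qquad(1\leq l\leq r).
\]
The map $(\Phi_1,\dots,\Phi_r)$ is onto $\Z^r$.

A non-zero character factoring through this map has the form $\sum_{l=0}^rt_l\varphi_l$ with $\sum_lL^lt_l=0$. Let $j$ be the largest index with $t_j\neq0$. Then $j\geq1$ and
\[
L^j|t_j|\leq\sum_{l<j}L^l|t_l|\leq\frac{L^j-1}{L-1}\,\max_{l<j}|t_l|.
\]
So some $i<j$ satisfies $|t_i|>(L-1)|t_j|\geq\Lambda|t_j|$, and $(t_i\varphi_i,t_j\varphi_j)$ lies in $\A(G_i\times G_j;\Z)$. By Lemma \ref{lem:dom}, each of the groups
\[
K_a=\ker(\Phi_1,\dots,\Phi_a)\qquad(1\leq a\leq r)
\]
has a finitely dominated classifying space. Put $K_0=\pi_1F_0$.

We construct the bundles by induction. Let $1\leq a\leq r$, and suppose that $F_{a-1}$ is a closed aspherical manifold with fundamental group $K_{a-1}$ and dimension $\dim F_0-a+1$. This dimension is at least $3(r+1)-r+1\geq6$. The restriction $\Phi_a:K_{a-1}\to\Z$ is onto with kernel $K_a$. By Theorem \ref{thm:farrell} and Remark \ref{rem:wh}, it is induced by a smooth bundle projection $F_{a-1}\to S^1$. The homotopy exact sequence shows that the fiber $F_a$ is connected and aspherical with fundamental group $K_a$. This completes the induction. \qed

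\end{document}
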